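\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tabularx}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\kncl}{\textsc{$k\times n$ Clique}}
\newcommand{\kkcl}{\textsc{$k\times k$ Clique}}
\newcommand{\kkperm}{\textsc{$k\times k$ Permutation Clique}}
\newcommand{\problem}[4]{\begin{center}\fbox{\parbox{0.9\linewidth}{#1\par
\noindent\begin{tabularx}{\linewidth}{rX}
Input: & #2\\ Parameter: & #3\\ Question: & #4
\end{tabularx}}}\end{center}}

\title{Slightly Superexponential Sum-of-Squares Proofs\\ and Semidefinite Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
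\maketitle

\begin{abstract}
Exhaustive search finds a $k$-clique in time $n^{O(k)}$. The usual evidence that
the exponent must be linear in $k$ rests on the Exponential Time Hypothesis,
whose refutation has recently been announced. The same is true of the
$2^{\Omega(k\log k)}$ bound of Lokshtanov, Marx and Saurabh for \kkcl. We show
that their reductions give \emph{unconditional} lower bounds for methods based on
semidefinite programming. The following bounds are tight up to the constant in
the exponent.
\begin{itemize}
\item There are explicit $k$-partite graphs, with $n$ vertices in each part and no
$k$-clique, for which every Sum-of-Squares refutation of the clique formula with
polynomially bounded coefficients has size $n^{\Omega(k)}$, whatever its degree.
This holds for all sufficiently large $k$ and $n$, with no relation between
them. It is enough that the coefficients are bounded in the squares, or in the
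multipliers of the axioms.
\item Every semidefinite relaxation that decides whether such a graph has a
$k$-clique has size $n^{\Omega(k)}$. Here the coefficients are unrestricted.
\item The semidefinite extension complexity of the quadratic assignment polytope
of order $k$ is $2^{\Theta(k\log k)}$.
\end{itemize}
We first prove an exponential lower bound for an artificial parity problem whose
variables are shared between two parties. We then pack its variables into the
rows of a table. The main new tool is an elementary construction of matrix square
roots with rapidly decaying Fourier coefficients.
\end{abstract}

\section{Introduction}

A lower bound for a parameterized problem tells us when to stop looking for a
better algorithm. Most such bounds are conditional, and many of the sharp ones
assume the Exponential Time Hypothesis (ETH). Lokshtanov, Marx and Saurabh
\cite{LMS} used ETH to explain why running times of the form $2^{O(k\log k)}$
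resist improvement. Their idea is to pack $\Theta(\log k)$ variables of a hard
instance into each row of a $k\times k$ table, so that choosing one cell per row
makes $\Theta(k\log k)$ binary decisions. A random reordering of each row then
turns the choice into a permutation.

Subexponential algorithms for 3SAT have now been announced; see \cite{SH} for an
account. The weaker hypothesis proposed there as a replacement for ETH cannot
tell $2^{k}$ from $2^{k\log k}$. It is therefore natural to ask for which kinds of
algorithms the old bounds can be proved outright. Semidefinite programming is an
important test case. Its strength is measured in two ways: by the size of a
semidefinite relaxation that works for all inputs, and by the size of a
Sum-of-Squares (SoS) proof that may be tailored to a single input.

For the clique problem, the \emph{degree} of SoS proofs is well understood
\cite{BHKKMP}. Their \emph{size} is a different matter. Degree $O(k)$ always
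suffices, which is far too little for the size--degree trade-off \cite{AH} to
apply when $k\le n$. Moreover, a proof can be short and still use monomials of
very high degree. De~Rezende, Potechin and Risse \cite{DPR} proved the bound
$n^{\Omega(k)}$ for the weaker Sherali--Adams system with polynomially bounded
coefficients, and pointed out that no nontrivial size lower bound was known for
SoS. We prove the optimal bound for SoS, in the worst case, under the same
restriction on coefficients.

In the first part of the paper we study a basic problem, a system of parity
constraints in which every variable is hidden in a constant-size gadget. In the
second part we apply the two ideas of \cite{LMS} to it and obtain three results.
\begin{itemize}
\item There are explicit no-instances of \kncl\ for which every SoS refutation
of size $s$ and magnitude $\Delta$ satisfies $s\Delta\ge n^{\Omega(k)}$
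(Theorem~\ref{th:sos}). Up to an additive 1, the magnitude is the largest value
that the sum of squares takes on a choice of one cell per row. In particular,
refutations with polynomially bounded coefficients have size $n^{\Omega(k)}$.
For constant $k$ this excludes refutations of size $f(k)\cdot n^{O(1)}$, and for
$n=k$ it gives $2^{\Omega(k\log k)}$.
\item Every semidefinite relaxation that decides \kncl\ has size $n^{\Omega(k)}$
(Theorem~\ref{th:sdp}).
\item Every semidefinite relaxation that decides \kkperm\ has size
$2^{\Omega(k\log k)}$, and so does every semidefinite description of the
quadratic assignment polytope (Theorem~\ref{th:perm}).
\end{itemize}
Packing variables into rows conserves hardness but does not create it. To reach
$n^{\Omega(k)}$ we need a bound $2^{\Omega(N)}$ for the basic problem on $N$
variables, with no loss in the exponent. The bound must also survive the packing,
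after which a single monomial can express an arbitrary condition on each row.
This is why the basic problem has two parties: each row will belong to one of
them, so every monomial becomes a matrix of rank at most one.

The proof complexity of clique formulas has a long history. The question of
$n^{\Omega(k)}$ lower bounds was raised for resolution in \cite{BGLR}. It was
answered for regular resolution on random graphs in \cite{ABRLNR}, and for general
resolution in the worst case by Atserias \cite{Atserias}, who formalizes a
reduction to clique inside resolution. For the binary encoding on dense random
graphs, cutting planes lower bounds appear in \cite{REGJR}. Lauria and
Nordstr\"om \cite{LN} obtained tight SoS size bounds for relativized formulas built
from clique formulas, but not for the clique formulas themselves. The closest
result to Theorem~\ref{th:sos} is that of \cite{DPR}. It concerns a weaker proof
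system, but it holds for random graphs, which ours does not.

For semidefinite relaxations, the closest work is that of Lee, Raghavendra and
Steurer \cite{LRS}, who proved the bound $2^{\Omega(t^{2/13})}$ for the correlation
polytope of order $t$. After packing, this is not even superpolynomial in $n$
for a fixed $k$. Our method gives $2^{\Omega(t)}$ (Corollary~\ref{cor:cor}). We know
of no earlier proof of that corollary, but many results have been announced in
recent months and we do not claim priority for it. Theorem~\ref{th:sos} is not a
formal consequence of any such bound, since a refutation may choose its monomials
after seeing the graph.

Several ingredients are borrowed. The pseudo-density for parity constraints is
due to Grigoriev \cite{Grigoriev}; see also \cite{Schoenebeck}. The plan of
approximating a positive semidefinite factorization by low-degree squares, and
testing it against a pseudo-density, comes from \cite{LRS}. Hiding variables in
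gadgets is the method of lifting \cite{GP,GLMWZ,KMR}, and the rank computation in
Lemma~\ref{lem:axioms} is modelled on \cite{PR,RMNPRV}. The step that we believe to
be new is Lemma~\ref{lem:root}, which takes square roots one coordinate at a time
and loses only a constant factor per coordinate.

\section{The basic problem}\label{sec:basic}

In this section we define a linear functional that behaves like the expectation
over the solutions of an unsatisfiable system. We show that it is almost
nonnegative on short sums of squares (Theorem~\ref{th:psd}) and almost zero on
short combinations of the constraints (Lemma~\ref{lem:axioms}).

All matrices are real, $\|\cdot\|$ is the Frobenius norm, and psd stands for
symmetric positive semidefinite. Expectations are over uniform distributions. We
use freely that $\|R^TR\|=\|RR^T\|$, that $\|C\|\le\Tr C$ for psd $C$, and that
$0\preceq C\preceq D$ implies $\|C\|\le\|D\|$. For a set $U$ of vertices of a graph,
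$\delta(U)$ is the set of edges with exactly one endpoint in $U$.

\begin{proposition}[Alon \cite{Alon}; see {\cite[Section 2]{KMPS}}]\label{prop:exp}
There is a constant $0<h\le1$ such that, for every even $N\ge6$, one can construct
in polynomial time a 3-regular graph on $N$ vertices with $|\delta(U)|\ge h|U|$
whenever $|U|\le N/2$.
\end{proposition}

\subsection{Parity constraints}

Let $N\ge8$ be divisible by 4, let $(V,E)$ be the graph of
Proposition~\ref{prop:exp}, and let $m=|E|=3N/2$. Set $c_v=-1$ for one vertex and
$c_v=1$ for all others. For $z\in\{\pm1\}^E$, $S\subseteq E$ and $U\subseteq V$, write
\[
z_S=\prod_{e\in S}z_e,\qquad c_U=\prod_{v\in U}c_v,\qquad
\chi_U(z)=c_U\,z_{\delta(U)}.
\]
Then $\chi_U=\prod_{v\in U}\chi_{\{v\}}$. We say that $z$ \emph{violates} $v$ if
$\chi_{\{v\}}(z)=-1$. As $\chi_V=-1$, every $z$ violates some vertex. Define
\[
p(z)=\sum_{|U|\le N/4}\chi_U(z),
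\]
and note that $|p(z)|\le2^N$. The next lemma is essentially from \cite{Grigoriev}.

\begin{lemma}\label{lem:parity}
The function $p$ has the following properties.
\begin{enumerate}
\item $\E_z[p(z)\chi_U(z)]=1$ whenever $|U|\le N/4$. In particular, $\E_z[p(z)]=1$.
\item $\E_z[p(z)\psi(z)^2]\ge0$ for every polynomial $\psi$ of degree at most $hN/16$.
\item If $z$ violates $v$, then $p(z)=\sum_{|U|=N/4,\ v\notin U}\chi_U(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $U$ \emph{small} if $|U|\le N/4$. We have
$\delta(U)\triangle\delta(U')=\delta(U\triangle U')$, so by expansion distinct small
sets have distinct boundaries. Hence $\E_z[p(z)z_S]$ equals $c_U$ if $S=\delta(U)$
for a small $U$, and equals 0 otherwise. This proves the first statement.

For the second, write $\psi=\sum_{|S|\le hN/16}\psi_Sz_S$. For two sets of size at
most $hN/16$, let $S\sim T$ mean that $S\triangle T=\delta(U)$ for a small $U$.
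Expansion then gives $|U|\le N/8$, and so $\sim$ is an equivalence relation. Fix a
representative $S_0$ of each class, and for $S\sim S_0$ write
$S\triangle S_0=\delta(U_S)$ with $|U_S|\le N/8$. Then $\E_z[p(z)z_Sz_T]$ is
$c_{U_S}c_{U_T}$ if $S\sim T$, and 0 otherwise. Therefore
\[
\E_z[p(z)\psi(z)^2]=\sum_{\text{classes }\mathcal C}
\Bigl(\sum_{S\in\mathcal C}c_{U_S}\psi_S\Bigr)^2\ge0 .
\]

For the third, if $v\notin U$ and $|U|<N/4$, then the terms of $U$ and
$U\cup\{v\}$ cancel. The terms listed in the statement are the ones that remain.
\end{proof}

\subsection{Hiding the variables}

Fix once and for all a power of two $r\ge2^{512/h}$. Let $g$ be an $r\times r$
matrix with entries $\pm1$, whose rows are pairwise orthogonal and whose entries
sum to zero. To obtain one, take the $4\times4$ matrix with $-1$ on the diagonal
and $1$ elsewhere, negate two rows, and form the tensor product with the
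Sylvester--Hadamard matrix of order $r/4$.

The two parties hold $x\in X=[r]^E$ and $y\in Y=[r]^E$. Together they determine
the signs $z(x,y)\in\{\pm1\}^E$ given by $z(x,y)_e=g(x_e,y_e)$. For a matrix
$M\colon X\times Y\to\mathbb R$ we define
\[
\pE[M]=\E_{x,y}\bigl[p(z(x,y))\,M(x,y)\bigr].
\]
Since the entries of $g$ sum to zero, $z(x,y)$ is uniformly distributed. Thus, by
Lemma~\ref{lem:parity}(1),
\begin{equation}\label{eq:one}
\pE[1]=1\qquad\text{and}\qquad \pE[\chi_U(z(x,y))]=1\quad\text{for }|U|\le N/4 .
\end{equation}

\subsection{Square roots}

A matrix $M\colon X\times Y\to\mathbb R$ has \emph{psd rank} at most $d$ if there
are psd matrices $A(x)$ and $B(y)$ of order $d$ with $M(x,y)=\Tr(A(x)B(y))$. Our
goal is to show that $\pE[M]$ cannot be very negative when $d$ is small. We need
the following special case of a known inequality \cite{PS,BKS}, and include its
short proof.

\begin{lemma}\label{lem:ps}
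If $C$ and $D$ are psd, then $\|(C-D)^2\|\le\|C^2-D^2\|$.
\end{lemma}

\begin{proof}
Let $u$ be a unit eigenvector of $C-D$ with eigenvalue $\mu$. We have
$2(C^2-D^2)=(C-D)(C+D)+(C+D)(C-D)$, and so $u^T(C^2-D^2)u=\mu\,u^T(C+D)u$. Moreover,
$u^T(C+D)u\ge|u^T(C-D)u|=|\mu|$. Hence $|u^T(C^2-D^2)u|\ge\mu^2$. Square this and sum
over an orthonormal eigenbasis of $C-D$.
\end{proof}

Fix $y$ and sum $A(x)$ over those $x$ that produce given signs $z$. The next lemma
says that for a typical $y$ the result, as a function of $z$, has a square root
whose coefficients decay exponentially with the degree. Let $\lambda=r^{-1/4}$.

\begin{lemma}\label{lem:root}
Let $A(x)$, $x\in X$, be psd matrices of order $d$. For every $y\in Y$ there are a
number $\kappa(y)\ge0$ and matrices $P_S=P_S(y)$, $S\subseteq E$, all of the same
shape and with $d$ columns, such that the following hold.
\begin{enumerate}
\item For every $z\in\{\pm1\}^E$, the matrix $P(z)=\sum_S\lambda^{|S|}z_SP_S$ satisfies
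\[
P(z)^TP(z)=\E_x\Bigl[A(x)\prod_{e\in E}\bigl(1+z_e\,g(x_e,y_e)\bigr)\Bigr].
\]
\item $\|P_S^TP_S\|\le\kappa(y)$ for every $S$.
\item $\E_y[\kappa(y)^2]\le4^m\E_x\|A(x)\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $E$ with $[m]$. For $e=m,m-1,\dots,0$ we construct psd matrices
$A_e(x_1,\dots,x_e)$ of order $2^{m-e}d$. They may depend on $y_{e+1},\dots,y_m$,
but not on $y_1,\dots,y_e$. We start with $A_m=A$.

Suppose that $A_e$ is given, where $e\ge1$. Fix $x_1,\dots,x_{e-1}$ and
$y_{e+1},\dots,y_m$, and abbreviate $A_e(x_1,\dots,x_{e-1},\alpha)$ by
$A_e(\alpha)$. Let
\[
\bar A=\E_\alpha[A_e(\alpha)],\qquad
\hat A=\E_\alpha[g(\alpha,y_e)A_e(\alpha)],\qquad
C_\pm=(\bar A\pm\hat A)^{1/2}.
\]
The psd square roots exist because $1\pm g(\alpha,y_e)\ge0$. Define
\[
R=\Bigl(\ \tfrac12(C_++C_-)\quad\ \tfrac1{2\lambda}(C_+-C_-)\ \Bigr),
\qquad A_{e-1}(x_1,\dots,x_{e-1})=R^TR .
\]
Let $Z_e=\binom{I}{\lambda z_eI}$, where $I$ is the identity matrix of the same
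order as $A_e$. Then $RZ_e$ is $C_+$ if $z_e=1$ and is $C_-$ if $z_e=-1$. Hence
\begin{equation}\label{eq:step}
Z_e^T\,A_{e-1}(x_1,\dots,x_{e-1})\,Z_e=
\E_\alpha\bigl[(1+z_e\,g(\alpha,y_e))A_e(\alpha)\bigr].
\end{equation}

Next we bound the norm of $A_{e-1}$. We have
\[
\|R^TR\|=\|RR^T\|\le\bigl\|\tfrac14(C_++C_-)^2\bigr\|
+\tfrac{\sqrt r}{4}\bigl\|(C_+-C_-)^2\bigr\| .
\]
The first term is at most $\|\bar A\|$, since
$\frac14(C_++C_-)^2+\frac14(C_+-C_-)^2=\bar A$. By Lemma~\ref{lem:ps}, the second
term is at most $\frac{\sqrt r}{2}\|\hat A\|$. Convexity gives
$\|\bar A\|^2\le\E_\alpha\|A_e(\alpha)\|^2$. The matrices $A_e(\alpha)$ do not
depend on $y_e$ and the rows of $g$ are orthogonal, so
\[
\E_{y_e}\|\hat A\|^2=\frac1{r^2}\sum_\alpha\|A_e(\alpha)\|^2
=\frac1r\E_\alpha\|A_e(\alpha)\|^2 .
\]
It follows that
\begin{equation}\label{eq:norm}
\E_{y_e}\|A_{e-1}(x_1,\dots,x_{e-1})\|^2
\le2\|\bar A\|^2+\frac r2\E_{y_e}\|\hat A\|^2
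\le4\E_\alpha\|A_e(\alpha)\|^2 .
\end{equation}

At the end we have a single psd matrix $A_0$ of order $2^md$, which depends on
$y$. Let $\kappa(y)=\|A_0\|$. Averaging \eqref{eq:norm} over the remaining variables
and applying it for each $e$ proves (3).

The product $Z=Z_1Z_2\cdots Z_m$ is a column of $2^m$ blocks, namely one block
$\lambda^{|S|}z_SI_d$ for each $S\subseteq E$. Split the columns of $A_0^{1/2}$ into
corresponding blocks $P_S$, so that $A_0^{1/2}Z=P(z)$. Applying \eqref{eq:step} for
$e=1,\dots,m$ shows that $Z^TA_0Z$ is the right-hand side of (1). Finally,
$P_S^TP_S$ is a diagonal block of $A_0$, which proves (2).
\end{proof}

The order of the matrices doubles in every step. This does no harm, because
\eqref{eq:norm} does not involve the order.

\begin{theorem}\label{th:psd}
If $M\colon X\times Y\to[0,\Delta]$ has psd rank at most $d$, then
$\pE[M]\ge-4^{-N}d\Delta$.
\end{theorem}

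\begin{proof}
Let $M(x,y)=\Tr(A(x)B(y))$, where we may assume that $M\ne0$. We first rescale the
factorization, in the spirit of \cite{BDP}. After compressing all matrices to the
span of the ranges of the $A(x)$, some convex combination of the $A(x)$ is
positive definite. Let $A_*$ be a convex combination of maximum determinant. The
derivative of $\log\det$ at $A_*$ in the direction $A(x)-A_*$ is at most zero, so
$\Tr(A_*^{-1}A(x))\le d$. Also $\Tr(A_*B(y))\le\Delta$, as this is a convex
combination of entries of $M$. Replace $A(x)$ by $A_*^{-1/2}A(x)A_*^{-1/2}$ and
$B(y)$ by $A_*^{1/2}B(y)A_*^{1/2}$. This preserves $M$ and ensures that
\[
\|A(x)\|\le d\quad\text{and}\quad\|B(y)\|\le\Delta\qquad\text{for all }x,y .
\]

Apply Lemma~\ref{lem:root}, fix $y$, and let $\psi(z)=P(z)B(y)^{1/2}$. For every
$w\in\{\pm1\}^E$ we have $p(w)=\E_z[p(z)\prod_e(1+z_ew_e)]$. Using this with
$w=z(x,y)$ gives
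\[
\E_x\bigl[p(z(x,y))M(x,y)\bigr]
=\E_z\bigl[p(z)\Tr(P(z)^TP(z)B(y))\bigr]=\E_z\bigl[p(z)\|\psi(z)\|^2\bigr].
\]
Write $\psi=\psi_0+\psi_1$, where $\psi_0$ consists of the terms with
$|S|\le hN/16$. Lemma~\ref{lem:parity}(2), applied to each entry of $\psi_0$, shows
that $\E_z[p(z)\|\psi_0(z)\|^2]\ge0$.

It remains to bound the effect of $\psi_1$. By Cauchy--Schwarz,
$\|P_SB(y)^{1/2}\|^2=\Tr(P_S^TP_SB(y))\le\kappa(y)\Delta$. The choice of $r$ gives
$\lambda^{hN/16}\le2^{-8N}$. Hence
\[
\|\psi(z)\|,\ \|\psi_0(z)\|\le2^m\sqrt{\kappa(y)\Delta},\qquad
\|\psi_1(z)\|\le2^{m-8N}\sqrt{\kappa(y)\Delta}.
\]
Since $\|\psi\|^2-\|\psi_0\|^2=\langle\psi_1,\psi+\psi_0\rangle$ and $|p|\le2^N$, we obtain
\[
\E_z\bigl[p(z)\|\psi(z)\|^2\bigr]\ge-2^{1+N+2m-8N}\kappa(y)\Delta .
\]
Lemma~\ref{lem:root}(3) gives $\E_y[\kappa(y)]\le2^md$. Averaging over $y$ and using
$m=3N/2$ yields $\pE[M]\ge-2^{1-5N/2}d\Delta\ge-4^{-N}d\Delta$.
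\end{proof}

\subsection{Multiples of the constraints}

Call a matrix $R\colon X\times Y\to\mathbb R$ \emph{refuted} if it has rank at most
one and there is a single vertex that is violated by $z(x,y)$ whenever
$R(x,y)\ne0$. The next lemma makes no assumption on the entries of the individual
summands.

\begin{lemma}\label{lem:axioms}
If $J$ is a sum of at most $s$ refuted matrices and $|J(x,y)|\le\Delta$ for all
$x,y$, then $|\pE[J]|\le4^{-N}\sqrt s\,\Delta$.
\end{lemma}

\begin{proof}
For $S\subseteq E$, let $H_S$ be the matrix with entries $z(x,y)_S$. It is a tensor
product of $|S|$ copies of $g$ and of all-ones matrices, so its rank is $r^{|S|}$.
The matrix $H_E$ has orthogonal rows, and thus its operator norm is $r^{m/2}$.
Define
\[
W(x,y)=J(x,y)\,p(z(x,y))\,H_E(x,y).
\]
Then $\pE[J]=r^{-2m}\langle W,H_E\rangle$ and $\|W\|\le r^m2^N\Delta$.

Let $R$ be one of the summands of $J$, and let $v$ be its violated vertex. By
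Lemma~\ref{lem:parity}(3), the contribution of $R$ to $W$ is
\[
\sum_{|U|=N/4,\ v\notin U}c_U\,R\circ H_{E\setminus\delta(U)},
\]
where $\circ$ is the entrywise product. Taking this product with $R$ only scales
rows and columns, and $|\delta(U)|\ge hN/4$. Therefore
$\operatorname{rank}W\le s\,2^Nr^{m-hN/4}$. The trace norm of $W$ is at most
$\sqrt{\operatorname{rank}W}\,\|W\|$, so
\[
|\pE[J]|\le r^{-2m}\cdot r^{m/2}\cdot\sqrt{s\,2^Nr^{m-hN/4}}\cdot r^m2^N\Delta
=2^{3N/2}\,r^{-hN/8}\sqrt s\,\Delta .
\]
The claim follows from $r^{-hN/8}\le2^{-64N}$.
\end{proof}

\section{Sum-of-Squares proofs for Clique}\label{sec:sos}

We view a $k$-partite graph as a table whose rows are the parts. A
\emph{selection} is a choice of one cell from each row.

\problem{\kncl}{A graph $G$ on $[k]\times[n]$ in which every row is an independent
set}{$k$}{Is there a selection whose cells are pairwise adjacent?}

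The \emph{clique formula} of $G$ has a variable $\xi_u$ and a twin variable
$\bar\xi_u$ for every cell $u$. Its \emph{selection axioms} are
\[
\xi_u^2-\xi_u=0,\qquad \xi_u+\bar\xi_u-1=0,\qquad
\sum_{a\in[n]}\xi_{(i,a)}-1=0\quad(i\in[k]).
\]
Their solutions are exactly the selections. In addition, there is an axiom
$\xi_u\xi_v=0$ for every pair of distinct nonadjacent cells. An \emph{SoS
refutation} is an identity
\begin{equation}\label{eq:sos}
-1=\sum_jf_j^2+\sum_{uv\notin E(G)}q_{uv}\,\xi_u\xi_v ,
\end{equation}
modulo the selection axioms, where $f_j$ and $q_{uv}$ are real polynomials of any
degree. Its \emph{size} is the number of distinct monomials that occur in the
$f_j$, plus the total number of terms in the $q_{uv}$. We charge nothing for using
the selection axioms, which only strengthens a lower bound. Its \emph{magnitude} is
the maximum of $1+\sum_jf_j^2$ over all selections.

Every no-instance has a refutation of size at most $n^k$ and magnitude 1. Indeed,
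$\prod_i\sum_a\xi_{(i,a)}$ equals 1 modulo the selection axioms, and each of its
$n^k$ monomials is divisible by some $\xi_u\xi_v$ with $u,v$ nonadjacent. We show that
this is optimal up to the constant in the exponent. For the rest of the paper, let
$\varepsilon=1/(36\log_2r)$.

\begin{theorem}\label{th:sos}
For all $k\ge16$ and $n\ge r^3$, one can construct in time $(kn)^{O(1)}$ a
no-instance $G$ of \kncl\ such that every SoS refutation of its clique formula, of
size $s$ and magnitude $\Delta$, satisfies $s\Delta\ge n^{\varepsilon k}$.
\end{theorem}

\begin{proof}
We apply the grouping of \cite[Theorem 2.4]{LMS} to the basic problem, keeping
the two parties in separate rows. Let
\[
\ell=\lfloor k/2\rfloor,\qquad\gamma=\lfloor(\log_rn)/3\rfloor,\qquad
N=4\lfloor\ell\gamma/4\rfloor .
\]
Then $\ell\ge8$, $\gamma\ge1$ and $N\ge\ell\gamma/2$. Using also $\ell\ge k/3$ and
$\gamma\ge(\log_rn)/6$, we get
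\begin{equation}\label{eq:N}
N\ge8,\qquad\gamma\le N/4,\qquad k\le2N+7,\qquad2^N\ge n^{\varepsilon k}.
\end{equation}
Take the graph $(V,E)$ of Section~\ref{sec:basic} for this $N$. Partition $V$ into
groups $V_1,\dots,V_\ell$ of size at most $\gamma$, some of which may be empty. Let
$E_i$ be the set of edges that have an endpoint in $V_i$. There are at most
$r^{3\gamma}\le n$ assignments in $[r]^{E_i}$. Label the cells of row $2i-1$ with these
assignments, using each at least once, and do the same in row $2i$. We call rows
$1,3,\dots,2\ell-1$ the \emph{$x$-rows} and rows $2,4,\dots,2\ell$ the \emph{$y$-rows}.
Two cells in different rows are adjacent, except in the following cases.
\begin{itemize}
\item Both lie in $x$-rows, or both lie in $y$-rows, and their labels disagree on
some edge.
\item They lie in rows $2i-1$ and $2i$, they have labels $\alpha$ and $\beta$, and the
signs $g(\alpha_e,\beta_e)$, $e\in E_i$, violate a vertex of $V_i$.
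\end{itemize}
In particular, if $k$ is odd, then the cells of the last row are adjacent to all
cells of the other rows. This defines $G$, and the construction takes polynomial
time.

Suppose that some selection is a clique. Its labels in the $x$-rows agree with
each other and cover $E$, so they define some $x\in X$. In the same way the
$y$-rows define some $y\in Y$. Then $z(x,y)$ violates no vertex, which is
impossible. Thus $G$ is a no-instance.

For $x\in X$ and $y\in Y$, let $\rho(x,y)$ be the following selection. In row $2i-1$
it takes the first cell labelled $x|_{E_i}$, and in row $2i$ the first cell labelled
$y|_{E_i}$. If $k$ is odd, it takes the first cell of the last row. Under
$\rho(x,y)$, each variable is a function of $x$ alone or of $y$ alone. Hence each
monomial, whatever its degree, becomes a product $a(x)b(y)$.

Now consider a refutation \eqref{eq:sos} of size $s$ and magnitude $\Delta$; clearly
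$s\ge1$. Let $M(x,y)$ and $J(x,y)$ be the values of its first and second sum at
$\rho(x,y)$. Then
\[
1+M+J=0,\qquad0\le M\le\Delta,\qquad|J|\le\Delta .
\]

We claim that $M$ has psd rank at most $s$. Let $a_t(x)b_t(y)$ be the values of the
distinct monomials that occur in the $f_j$, and write
$f_j=\sum_t\phi_{jt}\,a_t(x)b_t(y)$. Define vectors $\mathbf a(x)=(a_t(x))_t$ and
$\mathbf b_j(y)=(\phi_{jt}b_t(y))_t$. Then $M(x,y)=\Tr(A(x)B(y))$ for
$A(x)=\mathbf a(x)\mathbf a(x)^T$ and $B(y)=\sum_j\mathbf b_j(y)\mathbf b_j(y)^T$.

Next we claim that $J$ is a sum of at most $s$ refuted matrices. If $u$ and $v$ lie
in one row, or are nonadjacent by the first rule, then no $\rho(x,y)$ contains
both, and $q_{uv}\xi_u\xi_v$ contributes nothing. If they are nonadjacent by the
second rule, fix a vertex that their labels violate. This vertex is violated by
$z(x,y)$ whenever $\rho(x,y)$ contains both cells. So each term of $q_{uv}$,
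multiplied by $\xi_u\xi_v$, gives a refuted matrix.

Combining \eqref{eq:one}, Theorem~\ref{th:psd} and Lemma~\ref{lem:axioms}, we get
\[
0=\pE[1]+\pE[M]+\pE[J]\ge1-4^{-N}s\Delta-4^{-N}\sqrt s\,\Delta .
\]
Therefore $s\Delta\ge4^N/2\ge2^N$, and \eqref{eq:N} completes the proof.
\end{proof}

\begin{corollary}\label{cor:coef}
Consider an SoS refutation for the graph of Theorem~\ref{th:sos}. Suppose that all
coefficients of the $f_j$, or all coefficients of the $q_{uv}$, have absolute value
at most $n^{\varepsilon k/4}$. Then these polynomials have at least
$n^{\varepsilon k/6}/2$ terms in total.
\end{corollary}

\begin{proof}
Let $t\ge s$ be the total number of terms, and let $C=n^{\varepsilon k/4}$. Monomials
take the values 0 and 1 on selections. In the first case this gives
$\Delta\le1+C^2t^2$. In the second case \eqref{eq:sos} gives $\Delta\le Ct$. Either way
$2C^2t^3\ge s\Delta\ge n^{\varepsilon k}$.
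\end{proof}

The first case includes Nullstellensatz refutations over the reals with twin
variables and arbitrary coefficients, since these have no squares. The second case
includes certificates in which
$\sum_{uv\notin E(G)}\xi_u\xi_v-\frac12$ is written as a sum of squares with arbitrary
real coefficients, since these give $q_{uv}=-2$.

The proof uses only two facts about the encoding. Every variable depends on just
one of $x$ and $y$, and every axiom other than the nonadjacency axioms vanishes at
all $\rho(x,y)$. So it also applies when the row axioms are replaced by
$\sum_u\xi_u=k$. It applies as well to the encoding with variables ``$u$ is the
$i$-th vertex of the clique'', where we let the $i$-th vertex be the cell selected
in row $i$.

\section{Semidefinite programs for Clique}\label{sec:sdp}

For a selection $\rho$ with characteristic vector $\xi$, let $\Xi(\rho)=\xi\xi^T$. The
number of edges of $G$ inside $\rho$ is the value at $\Xi(\rho)$ of the linear function
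$e_G(\Xi)=\sum_{uv\in E(G)}\Xi_{uv}$. A set $Q$ has a \emph{semidefinite description of
size $d$} if it is an affine image of the intersection of the cone of $d\times d$ psd
matrices with an affine subspace. We say that $Q$ \emph{decides} \kncl\ if it contains
$\Xi(\rho)$ for every selection $\rho$, and
\[
e_G(\Xi)\le\binom k2-\frac12\qquad
\text{for every no-instance $G$ and every }\Xi\in Q .
\]
The convex hull of the points $\Xi(\rho)$ decides the problem, and it has a
description of size $n^k$.

We use the factorization theorem of \cite{FMPTW,GPT} in the following form.

\begin{proposition}\label{prop:fact}
Let $Q$ have a semidefinite description of size $d$. If $q_x$ are points of $Q$ and
$L_y$ are affine functions that are nonnegative on $Q$, then the matrix with
entries $L_y(q_x)$ has psd rank at most $d+1$.
\end{proposition}

Indeed, after passing to a face of the cone we may assume that the description is
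strictly feasible. By semidefinite duality, each $L_y$ then has the form
$\Tr(B_y\,\cdot\,)+b_y$ on the feasible matrices, with $B_y\succeq0$ and $b_y\ge0$.

\begin{theorem}\label{th:sdp}
Let $k\ge16$ and $n\ge r^3$. If $Q$ decides \kncl, then every semidefinite
description of $Q$ has size at least $n^{\varepsilon k}$.
\end{theorem}

\begin{proof}
We keep the notation of the proof of Theorem~\ref{th:sos}. For $y\in Y$, construct
$G_y$ in the same way as $G$, except that \emph{every} cell of row $2i$ gets the
label $y|_{E_i}$. As before, $G_y$ is a no-instance. For $x\in X$, let $\rho_x$ agree
with $\rho(x,y)$ in the $x$-rows and take the first cell of every other row. Define
\[
M(x,y)=\binom k2-\frac12-e_{G_y}(\Xi(\rho_x)).
\]
If $Q$ has a description of size $d$, then $M$ has psd rank at most $d+1$ by
Proposition~\ref{prop:fact}.

The selection $\rho_x$ contains one nonadjacent pair of $G_y$ for each group that
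has a vertex violated by $z=z(x,y)$, and no other nonadjacent pair. Hence
$0\le M\le k$ and
\[
M(x,y)=-\frac12+\sum_{i=1}^\ell\Bigl(1-\prod_{v\in V_i}\frac{1+\chi_{\{v\}}(z)}2\Bigr)
=-\frac12+\sum_{i=1}^\ell\Bigl(1-2^{-|V_i|}\sum_{U\subseteq V_i}\chi_U(z)\Bigr).
\]
Since $|V_i|\le\gamma\le N/4$, equation \eqref{eq:one} gives $\pE[M]=-\frac12$. By
Theorem~\ref{th:psd}, $d+1\ge4^N/(2k)$. By \eqref{eq:N} we have
$2k\le4N+14\le2^{N-1}$, and so $d\ge2^N\ge n^{\varepsilon k}$.
\end{proof}

The \emph{correlation polytope} of order $t$ is the convex hull of the matrices
$\xi\xi^T$ with $\xi\in\{0,1\}^t$.

\begin{corollary}\label{cor:cor}
Every semidefinite description of the correlation polytope of order $t$ has size
$2^{\Omega(t)}$.
\end{corollary}

\begin{proof}
Let $n=r^3$ and $k=\lfloor t/n\rfloor$, and project onto $kn$ of the $t$ indices. The
inequalities $(1-\sum_a\xi_{(i,a)})^2\ge0$ are affine in $\xi\xi^T$. The face on which
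all of them are tight is the convex hull of the points $\Xi(\rho)$. Projecting and
adding affine equations do not increase the size of a description, so
Theorem~\ref{th:sdp} applies.
\end{proof}

\section{Quadratic Assignment}\label{sec:perm}

\problem{\kkperm}{A graph $G$ on $[k]\times[k]$ in which every row is an independent
set}{$k$}{Is there a selection, with one cell in each column, whose cells are
pairwise adjacent?}

The \emph{quadratic assignment polytope} of order $k$ is the convex hull of the points
$\Xi(\pi)$, where $\pi$ ranges over the selections that are permutations. We say that
$Q$ decides \kkperm\ if it contains these points, and $e_G\le\binom k2-\frac12$ on $Q$
for every no-instance $G$ of this problem. The polytope itself does so, and it has a
description of size $k!$. The Birkhoff polytope shows that permutations alone need not
make a description large. With pairwise terms, however, $k!$ is essentially optimal.

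\begin{theorem}\label{th:perm}
If $Q$ decides \kkperm, then every semidefinite description of $Q$ has size
$2^{\Omega(k\log k)}$. In particular, the smallest semidefinite description of the
quadratic assignment polytope of order $k$ has size $2^{\Theta(k\log k)}$.
\end{theorem}

\begin{proof}
We adapt the random reordering of \cite[Theorem 2.5]{LMS}. Let $k\ge r^3$, and take
$G_y$, $\rho_x$ and $M$ from the proof of Theorem~\ref{th:sdp} with $n=k$. For a tuple
$\tau=(\tau_1,\dots,\tau_k)$ of permutations of $[k]$, move each cell $(i,a)$ to
$(i,\tau_i(a))$. Let $\tau G_y$ and $\tau\rho_x$ be the resulting graph and selection.
Then $\tau G_y$ is a no-instance of \kkperm. Define $M_\tau(x,y)=M(x,y)$ if $\tau\rho_x$
is a permutation, and $M_\tau(x,y)=0$ otherwise.

If $\tau\rho_x$ is a permutation, then $\Xi(\tau\rho_x)\in Q$ and
\[
M_\tau(x,y)=\binom k2-\frac12-e_{\tau G_y}(\Xi(\tau\rho_x)).
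\]
Let $Q$ have a description of size $d$. Zero rows do not affect psd rank, so by
Proposition~\ref{prop:fact} the psd rank of $M_\tau$ is at most $d+1$.

Choose the $\tau_i$ independently and uniformly at random. For each fixed $x$, the
selection $\tau\rho_x$ is uniformly distributed, so it is a permutation with
probability $k!/k^k\ge e^{-k}$. As $\pE$ is linear,
\[
\E_\tau\bigl[\pE[M_\tau]\bigr]=\frac{k!}{k^k}\,\pE[M]\le-\frac{e^{-k}}2 .
\]
Fix a $\tau$ with $\pE[M_\tau]\le-e^{-k}/2$. Theorem~\ref{th:psd} now gives
\[
d+1\ge e^{-k}\,\frac{4^N}{2k}\ge e^{-k}k^{\varepsilon k}=2^{\Omega(k\log k)}.\qedhere
\]
\end{proof}

\section{Conclusion}

We have shown that the bounds $n^{\Omega(k)}$ and $2^{\Omega(k\log k)}$ for clique
problems on tables need no complexity assumption when the algorithm is a
semidefinite relaxation, or an SoS proof with bounded coefficients. For relaxations
the results carry no restriction on the coefficients. For proofs they do, and our
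graphs are specially constructed. We leave three questions open.
\begin{itemize}
\item Does Theorem~\ref{th:sos} hold without the factor $\Delta$? Our proof says
nothing about refutations of magnitude above $n^{\varepsilon k}$, in which very large
squares cancel against very large multiples of the axioms.
\item Does the SoS size bound hold for random graphs, as the Sherali--Adams bound of
\cite{DPR} does?
\item Which other reductions of \cite{LMS} preserve the size of semidefinite
relaxations? \textsc{Closest String} is a natural first candidate.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Alon} N.~Alon, \emph{Explicit expanders of every degree and size},
Combinatorica, 41 (2021).

\bibitem{Atserias} A.~Atserias, \emph{Hard clique formulas for resolution},
arXiv:2601.12503, 2026.

\bibitem{ABRLNR} A.~Atserias, I.~Bonacina, S.~F. de~Rezende, M.~Lauria,
J.~Nordstr\"om, and A.~Razborov, \emph{Clique is hard on average for regular
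resolution}, J. ACM, 68 (2021).

\bibitem{AH} A.~Atserias and T.~Hakoniemi, \emph{Size-degree trade-offs for
Sums-of-Squares and Positivstellensatz proofs}, in CCC 2019.

\bibitem{BHKKMP} B.~Barak, S.~Hopkins, J.~Kelner, P.~Kothari, A.~Moitra, and
A.~Potechin, \emph{A nearly tight sum-of-squares lower bound for the planted clique
problem}, SIAM J. Comput., 48 (2019).

\bibitem{BGLR} O.~Beyersdorff, N.~Galesi, M.~Lauria, and A.~Razborov,
\emph{Parameterized bounded-depth Frege is not optimal}, ACM Trans. Comput. Theory,
4 (2012).

\bibitem{BKS} M.~Sh. Birman, L.~S. Koplienko, and M.~Z. Solomyak, \emph{Estimates of
the spectrum of a difference of fractional powers of self-adjoint operators}, Izv.
Vyssh. Uchebn. Zaved. Mat., 1975.

\bibitem{BDP} J.~Bri\"et, D.~Dadush, and S.~Pokutta, \emph{On the existence of 0/1
polytopes with high semidefinite extension complexity}, Math. Program., 153 (2015).

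\bibitem{REGJR} S.~F. de~Rezende, D.~Engstr\"om, Y.~Ghannane, D.~A. Janett, and
A.~Riazanov, \emph{Average-case hardness of binary-encoded clique in proof and
communication complexity}, in ICALP 2026; arXiv:2605.10941.

\bibitem{RMNPRV} S.~F. de~Rezende, O.~Meir, J.~Nordstr\"om, T.~Pitassi, R.~Robere, and
M.~Vinyals, \emph{Lifting with simple gadgets and applications to circuit and proof
complexity}, in FOCS 2020; arXiv:2001.02144.

\bibitem{DPR} S.~F. de~Rezende, A.~Potechin, and K.~Risse, \emph{Clique is hard on
average for Sherali--Adams with bounded coefficients}, arXiv:2404.16722; preliminary
version in FOCS 2023.

\bibitem{FMPTW} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, and R.~de~Wolf,
\emph{Exponential lower bounds for polytopes in combinatorial optimization}, J. ACM,
62 (2015).

\bibitem{GLMWZ} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman,
\emph{Rectangles are nonnegative juntas}, SIAM J. Comput., 45 (2016).

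\bibitem{GP} M.~G\"o\"os and T.~Pitassi, \emph{Communication lower bounds via critical
block sensitivity}, SIAM J. Comput., 47 (2018).

\bibitem{GPT} J.~Gouveia, P.~A. Parrilo, and R.~R. Thomas, \emph{Lifts of convex sets
and cone factorizations}, Math. Oper. Res., 38 (2013).

\bibitem{Grigoriev} D.~Grigoriev, \emph{Linear lower bound on degrees of
Positivstellensatz calculus proofs for the parity}, Theoret. Comput. Sci., 259 (2001).

\bibitem{KMPS} Karthik C.~S., D.~Marx, M.~Pilipczuk, and U.~Souza, \emph{Conditional
lower bounds for sparse parameterized 2-CSP: A streamlined proof}, arXiv:2311.05913.

\bibitem{KMR} P.~Kothari, R.~Meka, and P.~Raghavendra, \emph{Approximating rectangles
by juntas and weakly-exponential lower bounds for LP relaxations of CSPs}, in STOC 2017.

\bibitem{LN} M.~Lauria and J.~Nordstr\"om, \emph{Tight size-degree bounds for
sums-of-squares proofs}, Comput. Complexity, 26 (2017).

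\bibitem{LRS} J.~R. Lee, P.~Raghavendra, and D.~Steurer, \emph{Lower bounds on the size
of semidefinite programming relaxations}, in STOC 2015.

\bibitem{LMS} D.~Lokshtanov, D.~Marx, and S.~Saurabh, \emph{Slightly superexponential
parameterized problems}, SIAM J. Comput., 47 (2018); arXiv:1902.08723.

\bibitem{SH} MIT Hardness Group, J.~Brunner, E.~D. Demaine, F.~Frei, T.~Gomez,
M.~Hecher, J.~Li, and J.~Lynch, \emph{ETH is dead, long live SH}, arXiv:2611.02650, 2026.

\bibitem{PR} T.~Pitassi and R.~Robere, \emph{Lifting Nullstellensatz to monotone span
programs over any field}, in STOC 2018.

\bibitem{PS} R.~T. Powers and E.~St{\o}rmer, \emph{Free states of the canonical
anticommutation relations}, Comm. Math. Phys., 16 (1970).

\bibitem{Schoenebeck} G.~Schoenebeck, \emph{Linear level Lasserre lower bounds for
certain $k$-CSPs}, in FOCS 2008.

\end{thebibliography}
\end{document}
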